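\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\square$\vskip.5cm}

\newcommand{\Prob}{{\bf P}}
\newcommand{\E}{{\bf E}}
\newcommand{\W}{{\bf W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hin}{H_{\rm in}}
\newcommand{\Hout}{H_{\rm out}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The spectrum of intersection exponents\\ for three-dimensional Brownian motion}
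\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the moments defining the three-dimensional Brownian
intersection exponents $\xi(k,\lambda)$ have complete asymptotic
expansions, and that $\xi(k,\lambda)$ and all the correction exponents lie
on one complex analytic curve over the half-plane $\Re\lambda>0$. For
integer packets, we construct the correlation functions of arbitrary
networks of mutually avoiding paths. They are smooth, M\"obius covariant,
and satisfy an operator product expansion to all orders. The proofs rest on
a choice of Banach spaces on which the transfer operator is compact.

\medskip
\noindent {\bf Keywords:} Intersection exponent, Brownian motion, transfer
operator, analytic continuation, operator product expansion
\end{abstract}

\section{Introduction}

This paper studies, beyond leading order, the probability that packets of
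three-dimensional Brownian paths avoid each other.

An intersection exponent comes from the top eigenvalue of a transfer
operator, which extends weighted paths from one scale to the next. This
eigenvalue is usually separated from the rest of the spectrum by a coupling.
One obtains the first term of the asymptotics and local analyticity of the
exponent, but no description of the rest of the spectrum. Our aim is to
provide such a description and to draw its consequences.

\subsection{Intersection exponents in three dimensions}

Take $k$ Brownian motions in $\R^3$ started at the origin and another one,
$X$, started on the unit sphere, all independent. Stop each of them on the
sphere of radius $e^t$. Let $Z_t$ be the conditional probability, given the
first $k$ paths, that $X$ misses them. For $\lambda>0$,
\[\xi(k,\lambda):=-\lim_{t\to\infty}\frac{\log\E[Z_t^\lambda]}{t}.\]
When $\lambda$ is an integer, this is the exponent for two packets of $k$
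and $\lambda$ paths to be disjoint. Exponents for more than two packets are
defined in the same way.

The planar exponents were computed by Lawler, Schramm and Werner
\cite{LSW2,LSWa}, and are algebraic functions of $\lambda$. No formula is
known in three dimensions. There $\xi(1,2)=1$ and $1/2<\xi(1,1)<1$
\cite{BL,L98}, and the cut points of the path have dimension $2-\xi(1,1)$
\cite{L96}. Recent simulations give $\xi(1,1)\approx0.574$; they are fitted
to a power law with power corrections \cite{Shi}.

With the three-dimensional problem in mind, Vermesi \cite{V} carried out the
spectral gap argument of \cite{LSWa} for biased walks on cylinders. Lawler
and Vermesi \cite{LV} then proved exponential convergence to equilibrium for
two non-intersecting Brownian paths in $\R^3$, which gives one-term
asymptotics with a power error. Gao, Li, Li, Liu and Liu \cite{GL}
established a boundary Harnack principle off the Brownian trace and deduced
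that $\xi(k,\cdot)$ is real analytic on $(0,\infty)$. Holden, Lawler, Li and
Sun \cite{HLLS} constructed the one- and two-point functions of cut points.

\subsection{Summary of results}

Call a subset of $\CC$ \emph{left-finite} if it has finitely many points in
every half-plane $\{\Re z\le M\}$. Our main result is proved in
Section~\ref{sec:real}.

\begin{theorem}\label{thm:main}
Let $k\ge1$.
\begin{itemize}
\item[(a)] For every complex $\lambda$ with $\Re\lambda>0$ there are a
left-finite set $\Xi(k,\lambda)$ and nonzero polynomials $P_z$ such that,
for every $M$, as $t\to\infty$,
\[\E[Z_t^\lambda]=\sum_{z\in\Xi(k,\lambda),\ \Re z\le M}P_z(t)e^{-zt}+o(e^{-Mt}).\]
For real $\lambda$, the set $\Xi(k,\lambda)$ contains $\xi(k,\lambda)$.
\item[(b)] The function $\int_0^\infty e^{zt}\,\E[Z_t^\lambda]\,dt$ extends
from $\Re z<0$ to a meromorphic function of $(\lambda,z)$ on
$\{\Re\lambda>0\}\times\CC$. There is a holomorphic function $\mathcal D_k$
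on this domain, without zeros in $\Re z<0$, such that
$\mathcal D_k(\lambda,z)=0$ for all $z\in\Xi(k,\lambda)$.
\end{itemize}
\end{theorem}

The curve $\mathcal D_k=0$ takes the place of the algebraic curve that
describes the planar exponents. By the Weierstrass preparation theorem it is
locally a finite branched cover of the $\lambda$-plane. Thus, as long as it
stays finite, a continuation of $\xi(k,\cdot)$ in the right half-plane meets
only algebraic branch points.

Here is the idea of the proof. We identify a configuration inside a ball
with its response to all possible environments outside the ball, and allow
environments to send in extra paths. The pieces of path that a distant
environment produces near the ball are dominated by one finite measure. For
integer $\lambda$, this alone makes the transfer operator compact. For
general $\lambda$, the environment also carries a complex boundary condition
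for $X$. We show that the boundary conditions it induces at a smaller scale
form a relatively compact family, on which responses are equicontinuous. The
use of holomorphic functions to make a transfer operator compact goes back
to Ruelle \cite{Ru}, and our sector condition is in the spirit of the complex
cones of \cite{Rugh}.

For integer packets we can also treat several points at once. Fix $q$
colors. A \emph{network} $\Gamma$ is a finite multigraph on $\{1,\dots,N\}$,
without loops or isolated vertices, whose edges are colored. The half-edges
at vertex $j$ form one packet of each color. Let $\xi_j$ be the exponent for
these packets to be mutually disjoint, and put
\[\Delta_j=\tfrac12\deg(j)+\xi_j.\]
Assign distinct points $z_i$ of the open unit ball to the half-edges $i$ at
$j$. Given distinct $x_1,\dots,x_N\in\R^3$, place half-edge $i$ at
$x_j+\eps z_i$. Each edge $e$ now has two endpoints $a_e,b_e$. We join them
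by a Brownian motion from $a_e$ conditioned to end at $b_e$, independently
for different edges, and set
\[\mathcal Z_\eps(x_1,\dots,x_N)=\prod_e|a_e-b_e|^{-1}\;
\Prob\{\text{paths of different colors are disjoint}\}.\]

\begin{theorem}\label{thm:cov}
For every network there is a positive $C^\infty$ function $\cG_\Gamma$ of
$N$ distinct points such that
\[\lim_{\eps\to0}\eps^{-(\xi_1+\dots+\xi_N)}\mathcal Z_\eps(x_1,\dots,x_N)
=c_1\cdots c_N\,\cG_\Gamma(x_1,\dots,x_N),\]
where $c_j>0$ depends only on the colored points $z_i$ at $j$. For every
M\"obius map $g$ that is finite at $x_1,\dots,x_N$,
\[\cG_\Gamma(gx_1,\dots,gx_N)=\prod_j|g'(x_j)|^{-\Delta_j}\,\cG_\Gamma(x_1,\dots,x_N).\]
\end{theorem}

The next theorem describes what happens when some of the points merge.

\begin{theorem}\label{thm:ope}
There is a left-finite set $\Sigma$, depending only on $q$, with the
following property. Let $\Gamma$ be a network and $2\le l<N$. Let
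$x=(x_1,\dots,x_l)$ be distinct points and $y=(x_{l+1},\dots,x_N)$ distinct
nonzero points. For every $M$, as $\eps\to0$,
\[\eps^{\Delta_1+\dots+\Delta_l}\,\cG_\Gamma(\eps x,y)
=\sum_{\Delta\in\Sigma,\ \Re\Delta\le M}\cG_\Delta(y)\big[\eps^{D}C_\Delta(x)\big]+o(\eps^M).\]
Here $C_\Delta(x)$ lies in a finite-dimensional space $V_\Delta$, $D$ is an
operator on $V_\Delta$ with $D-\Delta$ nilpotent, and $\cG_\Delta(y)$ is a
linear form on $V_\Delta$. Both $C_\Delta$ and $\cG_\Delta$ are smooth. The
objects $V_\Delta,D,C_\Delta$ depend only on the half-edges at $1,\dots,l$
and on which of them are joined to each other. Powers of $\log\eps$ do
occur, already for two disjoint edges of different colors.
\end{theorem}

In Section~\ref{sec:corr} the elements of $V_\Delta$ are constructed as
local fields, with covariant correlation functions and product expansions of
their own. This is the structure of a logarithmic conformal field theory. It
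contains the dimension $1+\xi(1,1)\in(3/2,2)$, which is not a dimension of
the free field. Field-theoretic descriptions of mutually avoiding paths have
long been used in physics \cite{Du,FH}, and logarithms are expected in
polymer models \cite{Ca}. For related rigorous results in the plane, see
\cite{CFSX,Cam}. The idea that a compactness property yields point fields
and product expansions comes from algebraic quantum field theory
\cite{HS,FrH,Bo}, where that property is an axiom.

All our expansions are asymptotic. We do not prove that they converge, and
we do not compute any new exponent. The boundary Harnack principle of
\cite{GL} is used only for Theorem~\ref{thm:main}.

\subsection{A word on notation}

Balls $B(x,r)$ are open, $B_s=B(0,s)$ and $S_s=\partial B_s$. The ball $aB$
has the center of $B$ and $a$ times its radius, and $\delta_a(x)=ax$. For
functions on subsets of $\R^3$, $\|\cdot\|$ is the supremum norm, and for
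kernels it is the corresponding operator norm. Throughout, $L=100$. The
positive constants $c,C$ may differ at each appearance.

\section{Brownian paths seen from a ball}

\subsection{Path measures}

A \emph{guide} is a positive harmonic function $h$ on a domain
$\Omega_h\subset\R^3$. Let $\Prob^h_x$ be the law of the $h$-process from
$x$, and $\W^h_x=h(x)\Prob^h_x$. The \emph{trace} of a path is the set it
visits strictly between time zero and its lifetime. We use the following
standard facts; see \cite{Doob} and \cite[Section 2]{HLLS}.
\begin{itemize}
\item[(M)] On the event that a stopping time precedes the lifetime,
$\W^h_x$ is obtained by running Brownian motion up to that time, on the
event that it has not left $\Omega_h$, and continuing with $\W^h$. The path
eventually leaves every compact subset of $\Omega_h$.
\item[(R)] Write $\mu_{x,y}=\W^h_x$ for $h=|\cdot-y|^{-1}$. The time
reversal of $\mu_{x,y}$ is $\mu_{y,x}$.
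\item[(K)] Up to a time change, a M\"obius map $g$ sends $\Prob_x^h$ to
$\Prob^{gh}_{gx}$, where $(gh)(gz)=|g'(z)|^{-1/2}h(z)$. It sends $\mu_{x,y}$
to $|g'(x)|^{1/2}|g'(y)|^{1/2}\mu_{gx,gy}$.
\end{itemize}
Given a ball, let $\sigma$ be the uniform probability on its boundary and
$p_y$ its Poisson kernel with pole $y$, equal to $1$ at the center. If the
closed ball lies in $\Omega_h$, then (M) gives, for $x$ in the ball,
\begin{equation}\label{exit}
\W^h_x=\int \W_x^{p_y}\oplus \W^h_y\ \sigma(dy),
\end{equation}
where $\oplus$ is concatenation. This also holds for $h=|\cdot-y'|^{-1}$
with $y'$ on the boundary, since this $h$ is the Poisson integral of its
boundary values.

\subsection{Sources, environments and states}

A \emph{type} $\tau$ is a finite set of colored \emph{ends}, together with
some disjoint \emph{pairs} of ends of equal color. It is \emph{simple} if
there are no pairs. A \emph{source} $\alpha$ in a ball $B$ consists of a
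position $x_i\in B$ for each end, paired ends having different positions,
and compact sets $A_1,\dots,A_q\subset B$. It is \emph{plain} if the $A_c$
are empty and ends of different colors have different positions.

\begin{definition}
An \emph{environment} $\beta$ outside $B$ consists of:
\begin{itemize}
\item a set of pairs, called \emph{joined}; the ends not in these pairs are
\emph{open};
\item a guide $h_i$ for each open end;
\item $n\ge0$ \emph{spectators}, each with a color, a guide $h$, and a
starting point in $\Omega_h\setminus B$;
\item closed sets $F_1,\dots,F_q$ disjoint from $B$.
\end{itemize}
The domain of every guide must contain $B$. The set of environments is
$\cE_\tau(B)$.
\end{definition}

To $(\alpha,\beta)$ we attach a family of colored paths, under the product
of $\W^{h_i}_{x_i}$ for open ends, $\mu_{x_i,x_j}$ for joined pairs, and the
$h$-process laws of the spectators. Let $\Psi_\alpha(\beta)$ be the measure
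of the event that traces of different colors are disjoint and that traces of
color $c$ avoid $A_c\cup F_c$. For $B=B(o,r)$ and $f:\cE_\tau(B)\to\CC$, put
\[w_B(\beta)=2^n\prod_{i\text{ open}}r^{1/2}h_i(o),\qquad
\|f\|_B=\sup_{\beta\in\cE_\tau(B)}\frac{|f(\beta)|}{w_B(\beta)}.\]
We write $w=w_{B_1}$. By Harnack's inequality, $\|\Psi_\alpha\|_B<\infty$.

\begin{definition}
The space $\cH_\tau(B)$ of \emph{states} is the closed linear span, in this
norm, of the functions $\Psi_\alpha$ with $\alpha$ a source in $B$.
\end{definition}

If $B\subset B'$, then $\cE_\tau(B')\subset\cE_\tau(B)$, and restriction
$\cH_\tau(B)\to\cH_\tau(B')$ is bounded, again by Harnack's inequality. A
similarity $g$ acts on environments by (K), and
\begin{equation}\label{cov}
\Psi_\alpha(g^{-1}\beta)=\prod_i|g'(x_i)|^{1/2}\,\Psi_{g\alpha}(\beta).
\end{equation}
Hence $g_*f=f\circ g^{-1}$ is an isometry of $\cH_\tau(B)$ onto
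$\cH_\tau(gB)$.

A \emph{probe} on $B$ is an environment whose guides are Poisson kernels
$p_y$ of $LB$, whose spectators start on $\partial B$, and in which
$F_c=(\R^3\setminus LB)\cup O_c$ with $O_c$ compact.

\subsection{Preparation lemmas}\label{sec:prep}

We first show that, seen from small balls, every environment is a mixture of
probes. Let $\tau$ be obtained from the disjoint union of types
$\tau_1,\dots,\tau_N$ by pairing some unpaired ends that belong to different
$\tau_j$. Let $B^1,\dots,B^N$ be balls such that the closures of the $LB^j$
are disjoint and lie in $B$. Let $\sigma_j$ be the uniform probability on
$\partial(LB^j)$.

Fix $\beta\in\cE_\tau(B)$. Declare each joined pair whose ends are in the
same $\tau_j$ to be either \emph{confined} or \emph{escaping}; all other
joined pairs are escaping. Let $\Lambda_\beta$ be the sum, over these
choices, of the product of the following measures:
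\begin{itemize}
\item $\int\W_y^{h_i}\sigma_j(dy)$ for each open end $i\in\tau_j$;
\item $\iint\mu_{y,y'}\,\sigma_j(dy)\sigma_l(dy')$ for each escaping pair
with ends in $\tau_j$ and $\tau_l$;
\item the law of each spectator.
\end{itemize}
This is a finite measure on families $\eta$ of paths. Cut each path when it
hits some $\partial B^j$, then when it next hits $\partial(LB^j)$, and so
on. The pieces from $\partial B^j$ to $\partial(LB^j)$ are \emph{inner}. The
other pieces, including their endpoints on these spheres, are \emph{outer}.

Define a probe $\zeta_j(\eta)$ of type $\tau_j$ on $B^j$ as follows. Its
joined pairs are the confined ones. Every other end has guide $p_y$, where
$y$ is the corresponding endpoint in $\eta$. Each inner piece in $LB^j$,
from $u$ to $v$, gives a spectator of the same color with start $u$ and
guide $p_v$. Finally, $O_c$ is the part in $\overline{LB^j}$ of the outer
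pieces of colors other than $c$.

\begin{lemma}\label{lem:cut}
Let $\alpha_j$ be a source of type $\tau_j$ in $B^j$, and let $\alpha$ be
their union. The family attached to $(\alpha,\beta)$ is obtained by taking
$\eta$ under $\Lambda_\beta$, erasing its inner pieces, and inserting
independently the families attached to $(\alpha_j,\zeta_j(\eta))$, with
confined pairs restricted to stay in $LB^j$. Consequently,
\begin{equation}\label{cut}
\Psi_\alpha(\beta)=\int\chi_\beta(\eta)\prod_j\Psi_{\alpha_j}(\zeta_j(\eta))\,\Lambda_\beta(d\eta),
\end{equation}
where $\chi_\beta$ indicates that outer pieces of different colors are
disjoint and that those of color $c$ avoid $F_c$.
\end{lemma}

\begin{proof}
Apply \eqref{exit} to each open end. A joined pair starting in $B^j$ either
stays in $LB^j$ or leaves it. In the second case, cut it at its first exit
by (M), reverse the remainder by (R), and apply \eqref{exit}. After these
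initial and final pieces are removed, what remains has measure
$\Lambda_\beta$. By (M) and \eqref{exit}, given the outer pieces, the inner
pieces are independent with laws $\Prob_u^{p_v}$. This proves the first
assertion.

The paths inserted in $LB^j$ cannot meet the sets $F_c$ of $\beta$, the
other sources, or the paths inserted elsewhere. The outer pieces cannot meet
the sets $A_c$. The remaining constraints are exactly those in $\chi_\beta$
and in the $\Psi_{\alpha_j}(\zeta_j)$.
\end{proof}

Now take $N=1$ and $B^1=B_1$, and write $\zeta=\zeta_1$. Fix $s\ge L$ and
put $R=L^2s$. The \emph{visits} of a path are its successive pieces from a
first time in $\overline B_s$ to the next time on $S_{Ls}$. The
\emph{record} $\theta$ of $\eta$ consists of the status of each pair, the
whole path of each escaping pair, the list of visits of each open end and,
for each color, the sequence of lists of visits of those spectators that
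make at least one. The record determines $\eta$ inside $\overline B_s$, so
we may write $\zeta(\theta)$. Put
\[w(\theta)=w(\zeta(\theta))=2^{I},\qquad I=\text{number of inner pieces}.\]

\begin{lemma}\label{lem:dom}
There is a measure $m$ on records with $\int w\,dm<\infty$ such that, for
every $\beta\in\cE_\tau(B_R)$, the image of $\Lambda_\beta$ under
$\eta\mapsto\theta$ is at most $w_{B_R}(\beta)\,m$.
\end{lemma}

\begin{proof}
Let $\nu_a$ be the law of Brownian motion started uniformly on $S_a$ and
stopped on $S_{Ls}$. By the Poisson formula, a guide of $\beta$ varies by a
factor of at most $1.1$ on $\overline B_{Ls}$, and the hitting measure of
$S_s$ from a point of $S_{Ls}$ is at most $1.1/L$ times the uniform
probability. Hence, whenever an open end or a spectator is on $S_{Ls}$, its
next visit has subprobability law at most $(2/L)\nu_s$. Put
\[\mu=\sum_{j\ge1}\big((2/L)\nu_s\big)^{\otimes j},\]
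and let $\mu_0$ be the unit mass at the empty list. The list of an open end
is dominated by $2h_i(0)\,\nu_L\otimes(\mu_0+\mu)$, and that of a spectator
by $\mu_0+\mu$. If there are $n_c$ spectators of color $c$, their sequence
of nonempty lists is dominated by
\[\sum_j\binom{n_c}{j}\mu^{\otimes j}\le2^{n_c}\sum_{j\ge0}\mu^{\otimes j}.\]
Let $m$ be the sum, over the statuses of the pairs, of the product of
$2\nu_L\otimes(\mu_0+\mu)$ for each open end, $\sum_j\mu^{\otimes j}$ for
each color, and $\iint\mu_{y,y'}\sigma_1(dy)\sigma_1(dy')$ for each escaping
pair. This gives the domination.

Under $\nu_L$ or $\nu_s$ the event $I\ge j$ has probability at most
$L^{-j}$, so $2^I$ has mean at most $2$. Therefore
$\int2^Id\mu\le\sum_{j\ge1}(4/L)^j<1$. An escaping pair has total mass
$1/L$, and by (M) the event $I\ge j\ge1$ has mass at most $L^{-j}$. Thus
$\int w\,dm<\infty$.
\end{proof}

Note that under $m$, once the lengths of all lists are fixed, the visits are
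independent stopped Brownian motions. Our last lemma turns compactness into
an expansion.

\begin{lemma}\label{lem:spec}
Let $\cH$ be a complex Banach space of functions with continuous point
evaluations. Let $(T_t)$ be a semigroup of contractions such that
$t\mapsto T_tf(\beta)$ is Borel for all $f,\beta$ and some $T_{t_0}$,
$t_0>0$, is compact. For each $M$ there is a finite-rank projection $\Pi_M$,
commuting with the semigroup, such that
\begin{equation}\label{rem}
\|T_t(1-\Pi_M)\|=O(e^{-M't})\quad\text{for some }M'>M.
\end{equation}
Its range $V^M$ increases with $M$. On $V^M$ we have $T_t=e^{-tD}$, where
$D$ does not depend on $M$ and has eigenvalues of real part at most $M$.
\end{lemma}

\begin{proof}
Let $\Pi_M$ be the Riesz projection of $T_{t_0}$ for the eigenvalues of
modulus at least $e^{-Mt_0}$. The spectral radius formula gives \eqref{rem}.
On $V^M$ the $T_t$ are invertible, so they extend to a homomorphism
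$\R\to GL(V^M)$. It is Borel, because evaluations span the dual of $V^M$,
and hence continuous.
\end{proof}

We write $V_\Delta$ for the generalized eigenspace of $D$ at $\Delta$, and
$\Pi_\Delta$ for the projection onto it.

\section{Analytic continuation of intersection exponents}\label{sec:real}

In this section $\lambda$ is fixed with $\Re\lambda>0$. There is one color,
$\tau$ consists of $k$ unpaired ends, and the sets $A_c,F_c$ are not used.
The paths act as an obstacle for one more Brownian motion $X$, whose hitting
time of $S_r$ is $\rho_r$. We use Lemma~\ref{lem:dom} with $s=L^3$ and
$R=L^5$. Let $\cC=\{z:|\arg z|\le\pi/4\}\cup\{0\}$.

\subsection{The operator}

\begin{definition}
A \emph{boundary condition} $\fb=(a,F,b,Q)$ consists of a radius $a\ge1$, a
closed set $F$ disjoint from $B_1$, a bounded Borel function
$b:S_{La}\to\CC$, and a complex kernel $Q$ taking bounded Borel functions on
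$S_a$ to such functions on $S_{La}$. We require that $Q=Q_0+Q_1$ with
\begin{equation}\label{adm}
Q_0\ge0,\qquad \|Q_0\|+\|Q_1\|\le\tfrac12,\qquad
b+Q_1\varphi\text{ is $\cC$-valued if }\|\varphi\|\le3\|b\|.
\end{equation}
\end{definition}

One may think that on reaching $S_{La}$ the path $X$ collects $b$ and
restarts from $S_a$ according to $Q$. For a closed set $A$ and
$x\in B_{La}$, let
\[H_Ag(x)=\E^x\big[g(X(\rho_{La}));\ X[0,\rho_{La})\cap A=\emptyset\big].\]
The equation
\begin{equation}\label{bvp}
u=H_A(b+Qu)
\end{equation}
has a unique bounded solution, and $\|u\|\le2\|b\|$. The solution is
$\cC$-valued, since $u=\sum_j(H_AQ_0)^jH_A(b+Q_1u)$ and $\cC$ is a closed
convex cone.

A source $\alpha$ now consists of the positions $x_1,\dots,x_k$ and one more
point $x_0\in B_1$. Let $\Psi_\alpha(\beta,\fb)$ be the integral of
$u(x_0)^\lambda$ over the family attached to $(\alpha,\beta)$, where $A$ in
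\eqref{bvp} is the closure of the union of $F$ and all the traces. We use
the principal branch, with $0^\lambda=0$. Let $\cH^\lambda$ be the closed
span of these functions under
\[\|f\|=\sup_{\beta\in\cE_\tau(B_1),\ b\ne0}\frac{|f(\beta,\fb)|}{w(\beta)\,\|b\|^{\Re\lambda}}.\]
Its elements are positively homogeneous of degree $\lambda$ in $b$, so the
supremum may be taken over $\|b\|=1$. Dilations act on boundary conditions
by transport. Put
\[T_tf(\beta,\fb)=f(\delta_{e^t}\beta,\delta_{e^t}\fb).\]
By Brownian scaling, $T_t\Psi_\alpha=e^{-kt/2}\Psi_{e^{-t}\alpha}$. Thus
$(T_t)$ is a semigroup of contractions of $\cH^\lambda$, with the
measurability required in Lemma~\ref{lem:spec}. Write $T=T_{\log R}$.

\begin{proposition}\label{prop:compact}
The operator $T^2$ is compact on $\cH^\lambda$.
\end{proposition}

\subsection{Preliminary estimates}

Consider a pair $(\beta,\fb)$ that has been dilated by $R$. Then
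$\beta\in\cE_\tau(B_R)$, $a\ge R$ and $F\cap B_R=\emptyset$. Take $\eta$
under $\Lambda_\beta$, and let $A$ be the closure of the union of $F$ and
the outer pieces. The set $A\cap\overline B_{L^3}$ is determined by the
record.

\begin{lemma}\label{lem:inward}
There is a boundary condition
$\fb(\eta)=(L,A\cap\overline B_{L^2},b',Q')$ such that, for every closed
$A'\subset\overline B_L$, the solutions of \eqref{bvp} for $\fb$ and for
$\fb(\eta)$, with obstacle $A\cup A'$, agree in $B_{L^2}$. Moreover
$\|b'\|\le2\|b\|$, and $Q'=Q_0'+Q_1'$ with
\begin{equation}\label{better}
Q_0'\ge0,\qquad\|Q'_0\|+\|Q'_1\|\le\tfrac14,\qquad
b'+Q'_1\varphi\text{ is $\cC$-valued if }\|\varphi\|\le12\|b'\|.
\end{equation}
\end{lemma}

\begin{proof}
Put $H'=H_{A\cup\overline B_L}$. For $\varphi$ on $S_L$ and $L<|x|<La$, let
\[K\varphi(x)=\E^x\big[\varphi(X(\rho_L));\ \rho_L<\rho_{La},\ X[0,\rho_L)\cap A=\emptyset\big],\]
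so that $|K\varphi(x)|\le L\|\varphi\|/|x|$. Let $u_\varphi$ be the bounded
solution of $u_\varphi=K\varphi+H'(b+Qu_\varphi)$. Then $\|u_0\|\le2\|b\|$
and
\begin{equation}\label{far}
|u_\varphi-u_0|\le2L^{-4}\|\varphi\|\quad\text{on }S_a.
\end{equation}
Define $b'$ and $Q'$ by $b'+Q'\varphi=u_\varphi|_{S_{L^2}}$.

Let $u$ solve \eqref{bvp} for $\fb$ with obstacle $A\cup A'$. By the strong
Markov property and uniqueness, $u=u_\varphi$ outside $\overline B_L$, where
$\varphi=u|_{S_L}$. So $u=b'+Q'u$ on $S_{L^2}$. The strong Markov property
at $\rho_{L^2}$ shows that $u$ solves \eqref{bvp} for $\fb(\eta)$.

The kernel $G=\sum_j(H'Q_0)^jH'$ is nonnegative, $\|G\|\le2$, and
\[u_\varphi=(K\varphi+GQ_0K\varphi)+G(b+Q_1u_\varphi).\]
On $S_{L^2}$, call the first term $Q_0'\varphi$ and the second
$b'+Q_1'\varphi$. Then $\|Q_0'\|\le L^{-1}+L^{-4}$, and
$\|Q_1'\|\le2L^{-4}$ by \eqref{far}. If
$\|\varphi\|\le12\|b'\|\le24\|b\|$, then $|u_\varphi|\le3\|b\|$ on $S_a$, so
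the second term is $\cC$-valued.
\end{proof}

By Lemmas \ref{lem:cut} and \ref{lem:inward},
\begin{equation}\label{mix}
f(\beta,\fb)=\int\ell_\eta(f)\,\Lambda_\beta(d\eta),\qquad
\ell_\eta(f):=f(\zeta(\eta),\fb(\eta)),
\end{equation}
first for $f=\Psi_\alpha$. In that case $\ell_\eta(f)$ is the integral of
$u(x_0)^\lambda$ over the inserted paths, so it is measurable in $\eta$.
Since $\|\ell_\eta\|\le(2\|b\|)^{\Re\lambda}w(\theta)$, both facts extend to
all $f\in\cH^\lambda$ by Lemma~\ref{lem:dom}.

We need the boundary Harnack principle of \cite[Theorem 1.5]{GL}, which
reads as follows. Let $U'$ be a domain, $U_0\subset U'$ a compact set, and
$\mathcal W$ the union of the ranges of finitely many independent Brownian
motions with fixed starting points. Almost surely there is $C_0<\infty$ such
that, for every closed $A\subset\mathcal W$ and all bounded positive
harmonic functions $v,v'$ on $U'\setminus A$ vanishing continuously at the
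regular points of $A\cap U'$,
\begin{equation}\label{bhp}
v(x)v'(y)\le C_0\,v(y)v'(x),\qquad x,y\in U_0\setminus A.
\end{equation}

\begin{lemma}\label{lem:fiber}
For $m$-almost every $\theta$, the set of all functionals $\ell_\eta$ that
arise from the record $\theta$, for any $(\beta,\fb)$ as above with
$\|b\|=1$, is relatively compact in the dual of $\cH^\lambda$.
\end{lemma}

\begin{proof}
Let $U=\{L<|x|<L^3\}$, $U'=\{2L<|x|<L^3/2\}$ and $U_0=S_{L^2}$. Under $m$
the visits are distributed as pieces of independent Brownian motions from
the origin. So for almost every $\theta$, \eqref{bhp} holds for
$A\cap\overline U$. This set also has zero two-dimensional Hausdorff measure
\cite{MP}, and hence has connected complement. Fix such a $\theta$; the
constants below may depend on it. The function
\[h(x)=\Prob^x\{X\text{ leaves $U$ before hitting }A\}\]
is positive on $U\setminus A$. By adding small multiples of $h$, we may use
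\eqref{bhp} for nonnegative functions. For $v$ on $S_{L^2}$ vanishing on
$A$, put $\|v\|_h=\sup|v|/h\ge\|v\|$. For kernels, $\|\cdot\|_h$ is the
operator norm from $\|\cdot\|$ to $\|\cdot\|_h$.

\smallskip
\emph{Step 1: two compact operators.} Given bounded Borel data on
$\partial U$, let $v(x)$ be their expectation at the exit from $U$, on the
event that $A$ has been avoided. Let $\Hin$ and $\Hout$ send data on $S_L$
and $S_{L^3}$, respectively, to $v|_{S_{L^2}}$. We claim that they are
compact for $\|\cdot\|_h$. From a bounded sequence of data, extract a
subsequence for which the harmonic functions $v_n$ converge pointwise on
$U$. Let $\tilde v(x)$ be the expectation of $|v_n-v_{n'}|$ at the exit from
$U'$, on the event that $A$ has been avoided. For a fixed
$y\in U_0\setminus A$, \eqref{bhp} gives
\[|v_n-v_{n'}|\le\tilde v\le C_0\,h\,\tilde v(y)/h(y)\quad\text{on }U_0.\]
Since $\tilde v(y)\to0$ as $n,n'\to\infty$, the claim follows.

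\smallskip
\emph{Step 2: the pairs $(b',Q')$ form a relatively compact set for
$\|\cdot\|_h$.} For $b'$ this holds because $b'=\Hout u_0$ and
$\|u_0\|\le2$. Next, the restriction of $u_\varphi-u_0$ to $S_{L^3}$ equals
$PQ'\varphi$, where $P$ solves the exterior problem of
Lemma~\ref{lem:inward} with $b=0$ and with $B_{L^2}$ in place of $B_L$. As
there, $\|P\|\le L^{-1}+L^{-3}\le1/2$. The strong Markov property gives
$Q'=\Hin+\Hout PQ'$, so
\[Q'=\Hin+\Hout P'\Hin,\qquad P'=P(1-\Hout P)^{-1},\quad\|P'\|\le1.\]
The image of the unit ball under $\Hin$ is relatively compact. On it, the
maps $\Hout P'$ are uniformly Lipschitz and take values in a fixed compact
set. The Arzel\`a--Ascoli theorem completes the step.

\smallskip
\emph{Step 3: room for complex perturbations.} We claim that there are
$c>0$ and $\gamma\in(0,\pi/4)$ such that, for every pair $(b',Q')$ with
$b'\ne0$, one of the two numbers $\omega=e^{\pm i\gamma}$ has the following
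property:
\begin{equation}\label{room}
(\omega b'+d,\;Q'+E)\text{ satisfies \eqref{adm} whenever }
\|d\|_h\le c\|b'\|,\ \|E\|_h\le c.
\end{equation}
Since $u_0=G(b+Q_1u_0)$ is $\cC$-valued, we can write
$u_0=v_+e^{i\pi/4}+v_-e^{-i\pi/4}$ with $v_\pm\ge0$, and \eqref{bhp} applies
to $v_\pm$. Choose $y\in U_0$ with $|b'(y)|\ge\|b'\|/2$. By symmetry, assume
$v_+(y)\ge v_-(y)$. Then \eqref{bhp} gives
\[v_-\le C_0v_+,\qquad v_+\ge \|b'\|\,h/(4C_0)\qquad\text{on }U_0.\]
Let $\|\varphi\|\le6\|b'\|$. By \eqref{better}, both
$b'\pm2Q_1'\varphi$ are $\cC$-valued. Hence the two coordinates of
$b'+Q_1'\varphi$ lie in $[v_+/2,3v_+/2]$ and $[v_-/2,3v_-/2]$. Off $A$, its
argument therefore lies in $[-\pi/4+2\gamma,\pi/4]$, where
$\tan2\gamma=1/(3C_0)$, and its modulus is at least $v_+/2$. Take
$\omega=e^{-i\gamma}$. The function
\[\omega b'+Q_1'\varphi=\omega\big(b'+Q_1'(\varphi/\omega)\big)\]
is at distance at least $(\sin\gamma)\|b'\|h/(8C_0)$ from the complement of
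$\cC$. For small $c$ it stays in $\cC$ when $d+E\varphi$ is added, since
$|d+E\varphi|\le7c\|b'\|h$. Also $3\|\omega b'+d\|\le6\|b'\|$ and
$\|Q_0'\|+\|Q_1'+E\|\le1/2$. This proves \eqref{room}.

\smallskip
\emph{Step 4: equicontinuity.} With $\theta$ fixed, $\ell_\eta(f)$ depends
only on $(b',Q')$; call it $f[b',Q']$. If $\|b'\|<\eps\le1$, this functional
has norm at most $C\eps^{\Re\lambda}$. Suppose $\|b'\|\ge\eps$, and let
$(b'',Q'')$ be another pair at $\|\cdot\|_h$-distance at most
$\delta<c\eps/2$. By \eqref{room}, the function
\[z\mapsto f\big[\omega b'+z\omega(b''-b'),\;Q'+z(Q''-Q')\big]\]
is defined on $|z|<c\eps/\delta$ and is bounded there by $C\|f\|$.

This function is holomorphic. Indeed, $u(x_0)$ is holomorphic in $z$ and
$\cC$-valued, so it is constant or has no zeros. This settles
$f=\Psi_\alpha$, and the general case follows by uniform convergence. Its
values at $0$ and $1$ are $\omega^\lambda f[b',Q']$ and
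$\omega^\lambda f[b'',Q'']$. Cauchy's estimate gives
\[|f[b',Q']-f[b'',Q'']|\le C(\delta/\eps)\|f\|.\]
Together with Step 2, this shows that the functionals form a totally bounded
set.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compact}}

Let $Y$ be a separable closed subspace of $\cH^\lambda$. Choose a sequence
$(\beta_j,\fb_j)$ with $\|b_j\|=1$ such that
\[\|Tf\|=\sup_j|Tf(\beta_j,\fb_j)|/w(\beta_j),\qquad f\in Y.\]
By Lemma~\ref{lem:dom}, the record has measure $\kappa_jm$ under
$\Lambda_{\delta_R\beta_j}/w(\beta_j)$, with $0\le\kappa_j\le1$. Define a
finite measure $\bar m$ on sequences $(\theta,\eta_1,\eta_2,\dots)$ as
follows. The record $\theta$ has measure $m$. Given $\theta$, the $\eta_j$
are independent, with the conditional laws of $\Lambda_{\delta_R\beta_j}$
given the record. Put $\ell_j=\kappa_j(\theta)\ell_{\eta_j}$, read as $0$ if
$\kappa_j(\theta)=0$. By \eqref{mix},
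\[Tf(\beta_j,\fb_j)/w(\beta_j)=\int\ell_j(f)\,d\bar m.\]
The functions $d_n=\sup_j\min_{i\le n}\|\ell_j-\ell_i\|_{Y^*}$ are
measurable, because $Y$ is separable. They are bounded by $Cw(\theta)$, and
they tend to zero almost everywhere by Lemma~\ref{lem:fiber}. So for every
$\eps>0$ there is $n$ with $\int d_n\,d\bar m\le\eps$, and then
\begin{equation}\label{ac}
\|Tf\|\le\eps\|f\|+\sum_{i\le n}\int|\ell_i(f)|\,d\bar m,\qquad f\in Y.
\end{equation}

The rest is a standard argument for absolutely continuous operators
\cite[Chapter 15]{DJT}. By \eqref{ac} and dominated convergence, $T$ maps
weakly null sequences in $Y$ to norm null sequences. Next, the sum in
\eqref{ac} is at most $C_\eps\|Jf\|$, where $Jf=(\ell_i(f)/w)_{i\le n}$
defines a bounded operator into $L^2(w\bar m;\CC^n)$. By the Hahn--Banach
theorem, $(T|_Y)^*$ maps the unit ball to within distance $\eps$ of the
image of a closed ball under $J^*$, which is weakly compact. Since $\eps$ is
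arbitrary, Grothendieck's lemma shows that $(T|_Y)^*$ is weakly compact.
Hence so is $T|_Y$.

Given a bounded sequence $f_n$, let $Y$ be the closed span of the $f_n$ and
the $Tf_n$. Along a subsequence, $Tf_n$ converges weakly in $Y$, and so
$T^2f_n$ converges in norm. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:main}}

Let $\alpha$ have $x_1=\dots=x_k=0$ and $|x_0|=1/2$. Let $\beta_0$ have no
spectators, and all guides equal to $1$ with domain $B_L$. Let
$\fb_0=(1,\emptyset,1,0)$. By scaling,
\[T_t\Psi_\alpha(\beta_0,\fb_0)=e^{-kt/2}\,\E\big[Z^\lambda_{t+\log(2L)}\big].\]
Proposition~\ref{prop:compact} and Lemma~\ref{lem:spec} now give the
expansion in (a).

The transform $\mathcal L(\lambda,z)=\int_0^\infty e^{zt}\E[Z_t^\lambda]dt$
is holomorphic on $\{\Re\lambda>0,\ \Re z<0\}$. By the expansion, each
$\mathcal L(\lambda,\cdot)$ extends meromorphically to $\CC$, with poles
exactly at $\Xi(k,\lambda)$. For real $\lambda$ the function
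$\E[Z_t^\lambda]$ is nonnegative. By Landau's theorem, the abscissa of
convergence $\xi(k,\lambda)$ is then a singularity. This completes (a).

We now use Rothstein's theorem \cite{Ro}: if a function is holomorphic on a
product of discs $\Omega\times\Omega'$, and extends meromorphically to $\CC$
in the second variable for every value of the first, then it extends to a
meromorphic function on $\Omega\times\CC$. Covering the half-plane by discs,
we obtain the joint extension of $\mathcal L$. Its polar set is an analytic
curve that misses $\{\Re z<0\}$ and contains every $(\lambda,z)$ with
$z\in\Xi(k,\lambda)$. The second Cousin problem is solvable on a convex
domain, so this curve is the zero set of a holomorphic function
$\mathcal D_k$. \hfill$\square$

\section{The spectrum for packets of paths}

\subsection{The operator for a general type}

We return to $q$ colors and an arbitrary type $\tau$. From now on $s=L$ and
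$R=L^3$. On $\cH_\tau(B_1)$ put $T_tf=f\circ\delta_{e^t}$; this is
$(\delta_{e^{-t}})_*$ followed by restriction. If $\tau$ has $k$ unpaired
ends, then $\|T_t\|\le e^{-kt/2}$. The measurability required in
Lemma~\ref{lem:spec} follows from \eqref{cov}.

Let $T=T_{\log R}$, $\tilde m=wm$ and $Jf(\theta)=f(\zeta(\theta))/w(\theta)$.
By Lemmas \ref{lem:cut} and \ref{lem:dom},
\begin{equation}\label{mean}
Tf(\beta)=w(\beta)\int\kappa(\beta,\theta)\,Jf(\theta)\,\tilde m(d\theta),\qquad0\le\kappa\le1,
\end{equation}
where $w(\beta)\kappa(\beta,\cdot)m$ is the image of
$\chi_{\delta_R\beta}\Lambda_{\delta_R\beta}$. Let $\cK$ be the operator on
$L^2(\tilde m)$ whose kernel is a jointly measurable version of
$\kappa(\zeta(\theta),\theta')$. It is Hilbert--Schmidt, because $\tilde m$
is finite. By \eqref{mean},
\begin{equation}\label{inter}
JT=\cK J,\qquad\|Tf\|_{B_1}\le\|Jf\|_{L^1(\tilde m)}.
\end{equation}
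Hence $T^2$ is compact, and Lemma~\ref{lem:spec} applies. Let $\Sigma_\tau$
be the set of eigenvalues of $D$.

\begin{proposition}\label{prop:sigma}
The set $\Sigma=\bigcup_\tau\Sigma_\tau$ is left-finite.
\end{proposition}

\begin{proof}
Up to relabeling there are finitely many simple types with $k$ ends, and
their eigenvalues have real part at least $k/2$. So it suffices to show that
each $\Delta\in\Sigma_\tau$ is an eigenvalue for a simple type.

Let $v$ be an eigenvector. Choose a maximal set $\mathcal P$ of pairs such
that $v$ is nonzero on some environment whose unjoined pairs are exactly
$\mathcal P$. We identify such environments with environments of the simple
type $\tau'$ obtained by deleting the other pairs and unpairing those in
$\mathcal P$. Put $R'=LR^2$. For $f\in\cH_\tau(B_1)$ and
$\beta\in\cE_{\tau'}(B_{R'})$, let $f^\circ(\beta)$ be the part of
$\int\chi_\beta f(\zeta)\,d\Lambda_\beta$ in which no pair escapes. By
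Lemma~\ref{lem:dom}, $\|f^\circ\|_{B_{R'}}\le C\|f\|_{B_1}$. By maximality,
$v^\circ=v$ on $\cE_{\tau'}(B_{R'})$.

For a source $\alpha$, condition on the confined paths and add each of them
to the sets $A_c$ of the other colors. This writes $\Psi_\alpha^\circ$ as an
integral of functions $\Psi_{\alpha'}$ that are bounded in
$\cH_{\tau'}(B_L)$. Since $T^2$ is compact, they lie in a compact subset of
$\cH_{\tau'}(B_{R'})$. On that subset countably many evaluations generate
the topology, so the integral is a Bochner integral. Thus
$f^\circ\in\cH_{\tau'}(B_{R'})$ for sources, and by continuity for all $f$.
Taking $f=v$ and rescaling, we see that the restriction of $v$ to
$\cE_{\tau'}(B_1)$ is a nonzero state of type $\tau'$ with eigenvalue
$\Delta$.
\end{proof}

\subsection{The leading eigenvalue}

Let $\tau$ be simple, with $k\ge1$ ends. The \emph{marked points} of a probe
are the poles of its guides and the starting points of its spectators; each
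has a color. Join them to the center by closed segments. The probe is
\emph{clear} if segments of different colors meet only at the center and
segments of color $c$ miss $O_c$.

Let $\Theta_+$ be the set of records in which the recorded parts of outer
pieces of different colors are disjoint. Let $\Theta_0\subset\Theta_+$
consist of those in which no spectator makes a visit. Since $\kappa(\beta,\cdot)$
vanishes off $\Theta_+$, we restrict $\tilde m$ to $\Theta_+$;
\eqref{inter} still holds.

\begin{lemma}\label{lem:pos}
The probe $\zeta(\theta)$ is clear for almost every $\theta$. If $\zeta$ is
a clear probe on $B_1$, then $\Psi_\alpha(\zeta)>0$ for every plain source
$\alpha$, and $\kappa(\zeta,\cdot)>0$ almost everywhere on $\Theta_0$.
\end{lemma}

\begin{proof}
Under $m$ different visits are independent, and lines are polar. So almost
everywhere, the rays through the endpoints of a visit and of its inner
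pieces miss all other visits. This gives the first assertion.

Brownian motion in a ball or a spherical shell, conditioned to exit at a
given point, has positive probability to stay in any neighborhood of an arc
that leads to that point through the domain. For $\Psi_\alpha(\zeta)$, draw
arcs that follow the marked segments outside $B_1$, and complete them inside
$B_1$ so that arcs of different colors are disjoint. This is possible in
three dimensions. Thin neighborhoods of these arcs show that
$\Psi_\alpha(\zeta)>0$.

Under $\Lambda_{\delta_R\zeta}$, records without spectators have positive
density with respect to $m$, since all the hitting densities involved are
positive. Given such a record, the unrecorded pieces are independent
Brownian motions in $\{L<|x|<LR\}$ with prescribed starting and exit points.
Move the prescribed points on $S_L$ and $S_{L^2}$ radially to $S_{2L^2}$,
and those on $S_R$ and $S_{LR}$ radially to $S_{3L^2}$. Complete the arcs
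between these two spheres, keeping different colors disjoint. By the first
paragraph, and since $\zeta$ is clear, the arcs of color $c$ miss the visits
of other colors and the set $\delta_RO_c$. So for almost every record in
$\Theta_0$, we have $\chi=1$ with positive conditional probability.
\end{proof}

Let $\cH^+$ be the closed convex cone generated by the $\Psi_\alpha$.

\begin{proposition}\label{prop:pf}
The operator $D$ has a real, algebraically simple eigenvalue $\Delta_\tau$,
and its other eigenvalues have larger real part. There is an eigenvector
$\Phi_\tau\in\cH^+$, which is positive on clear probes. For a plain source,
$\Pi_{\Delta_\tau}\Psi_\alpha=c_\alpha\Phi_\tau$ with $c_\alpha>0$. The
intersection exponent of the packets formed by the ends of $\tau$ is
$\Delta_\tau-k/2$.
\end{proposition}

\begin{proof}
Let $\beta_0$ have no spectators, empty sets $F_c$, and guides equal to $1$
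with domain $B_L$. Then $e^{kt/2}T_t\Psi_\alpha(\beta_0)$ is the probability
that the packets are disjoint up to radius $Le^t$. Confining different
colors to disjoint cones shows that $T$ has spectral radius $r_0>0$.

We use the Krein--Rutman theorem \cite{KR}: if a compact operator with
positive spectral radius preserves a closed proper cone with dense span,
then the spectral radius is an eigenvalue with an eigenvector in the cone.
Applied to $T^2$, it gives $\Phi'\in\cH^+$. Then $\Phi=r_0\Phi'+T\Phi'$ is a
nonzero element of $\cH^+$ with $T\Phi=r_0\Phi$.

Deleting the spectators from a record can only increase
$\Psi_\alpha(\zeta(\theta))$, and hence $\Phi(\zeta(\theta))$. Since $m$ is
a product measure, if $J\Phi$ vanished almost everywhere on $\Theta_0$ it
would do so on $\Theta_+$, contrary to \eqref{inter}. So it does not.
Lemma~\ref{lem:pos} and \eqref{mean} now show that $\Phi$ is positive on
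clear probes. In particular, $\phi=J\Phi$ is positive almost everywhere, and
$\cK\phi=r_0\phi$.

By the Krein--Rutman theorem, the transpose $\cK^*$ has an eigenfunction
$\psi\ge0$ for its spectral radius. Pairing with $\phi$ shows that this
radius is $r_0$. Suppose that $\cK^*g=zg$ with $|z|=r_0$ and $g\ne0$. Then
$r_0|g|\le\cK^*|g|$, and pairing with $\phi$ gives equality almost
everywhere. For almost every $\theta'\in\Theta_0$, the kernel
$\kappa(\zeta(\cdot),\theta')$ is positive almost everywhere, so equality
forces $g$ to have constant argument. Thus $z=r_0$ and
$\langle g,\phi\rangle\ne0$. Since this holds for every eigenfunction, the
eigenspace has dimension one. There is no Jordan block, because the range of
$\cK^*-r_0$ is orthogonal to $\phi$.

By \eqref{inter}, $J$ embeds the generalized eigenspaces of $T$ for nonzero
eigenvalues into those of $\cK$. So $r_0$ is a simple eigenvalue of $T$, and
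the only one of that modulus. It follows that $T_t\Phi=e^{-t\Delta_\tau}\Phi$,
with $\Delta_\tau$ real by positivity, and that
\[\Pi_{\Delta_\tau}f=\frac{\langle\psi,Jf\rangle}{\langle\psi,\phi\rangle}\,\Phi.\]
Lemma~\ref{lem:pos} gives $c_\alpha>0$. Finally, conditioning on the exit
points from $B_L$ writes $\Phi(\beta_0)$ as an average of values on clear
probes. So $\Phi(\beta_0)>0$, which identifies the exponent.
\end{proof}

\section{Correlation functions}\label{sec:corr}

\subsection{Fields and their products}

\begin{definition}
A \emph{field of order $M$} at $x$ is a function $f$ on
$\bigcup_{r>0}\cE_\tau(B(x,r))$ that restricts to a state in every $B(x,r)$
and satisfies $\|f\|_{B(x,r)}=O(r^{-M''})$ as $r\to0$, for every $M''>M$.
\end{definition}

\begin{lemma}\label{lem:field}
Restriction to $B_1$ identifies the fields of order $M$ at the origin with
$V^M$. On them, $(\delta_\eps)_*=\eps^D$.
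\end{lemma}

\begin{proof}
For $v\in V^M$, the states $(\delta_r)_*(r^{-D}v)$ are restrictions of one
another, because $T_t=e^{-tD}$. They form a field of order $M$. Conversely,
given a field $f$, put $f_r=(\delta_{1/r})_*(f|_{B_r})$. Then
$f_r=T_tf_{re^{-t}}$. Letting $t\to\infty$ in \eqref{rem} gives
$f_r\in V^M$, and so $f_r=r^{-D}f_1$.
\end{proof}

We write $v(x)$ for the translate to $x$ of a field $v$ at the origin. Let
$\tau_1,\dots,\tau_N$ and $\tau$ be as in Section~\ref{sec:prep}.

\begin{lemma}\label{lem:prod}
Let $x_1,\dots,x_N$ be distinct points of a ball $B$. For small $r$, the map
$(\Psi_{\alpha_1},\dots,\Psi_{\alpha_N})\mapsto\Psi_{\alpha_1\cup\dots\cup\alpha_N}$
extends to a bounded multilinear map
$\prod_j\cH_{\tau_j}(B(x_j,r))\to\cH_\tau(B)$, given by \eqref{cut}.
\end{lemma}

\begin{proof}
Put $B^j=B(x_j,r)$ with $r\le1$. Then $\prod_jw_{B^j}(\zeta_j)\le2^I$, where
$I$ is the total number of inner pieces. By \eqref{cut}, it suffices to show
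that $\int2^Id\Lambda_\beta\le Cw_B(\beta)$. We treat each path separately.

Fix a smaller ball $B'$ concentric with $B$ and containing the $x_j$. On
$\overline{B'}$, each guide $h$ is comparable to its value at the center
$o$. For small $r$, Brownian motion hits $\bigcup_j\overline{B^j}$ with
probability at most $2/L$ from any $\partial(LB^l)$, and at most $Cr$ from
$\partial B'$. Let $i\ge1$. By (M), the event that a path has at least $i$
inner pieces has mass at most
\[Ch(o)(2/L)^i,\qquad r^{-1}(2/L)^i,\qquad Cr(2/L)^{i-1}\]
for an open end, an escaping pair and a spectator, respectively. So these
paths contribute factors of at most $Ch(o)$, $C(r)$ and $1+Cr$. The last is
at most $2$ for small $r$.
\end{proof}

In particular, fields have a product $v_1(x_1)\cdots v_N(x_N)\in\cH_\tau(B)$.
Products commute with restrictions and similarities, and they are
associative whenever the balls involved are small enough for
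Lemma~\ref{lem:prod}. Indeed, these identities hold for sources and extend
by continuity. If all ends of $\tau$ are paired, we write
$\langle v_1(x_1)\cdots v_N(x_N)\rangle$ for the value on the environment
with all pairs joined, no spectators, and empty sets $F_c$.

\subsection{Smoothness and M\"obius covariance}

\begin{lemma}\label{lem:smooth}
For every field $v$ and ball $B$, the map $x\mapsto v(x)$ is $C^\infty$ from
$B$ to $\cH_\tau(B)$.
\end{lemma}

\begin{proof}
Let $v$ have order $M_0$, and put $M=M_0+3$. For $f\in\cH_\tau(B_r)$ define
the field
\[\pi f=(\delta_r)_*\Pi_M(\delta_{1/r})_*f.\]
It does not change when $f$ is restricted to a larger ball, and $\pi$
commutes with dilations. By Lemma~\ref{lem:spec}, $\pi f=0$ if and only if
$\|f\|_{B_r}=o(r^{-M})$ as $r\to\infty$. This condition is invariant under
translations, since Harnack's inequality bounds the norm in $B_{2r}$ of the
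translate of $f$ by $a$ by $C\|f\|_{B_r}$ when $|a|\le r$.

Therefore $U(a)v'=\pi(v'(a))$ defines a locally bounded representation of
$\R^3$ on $V^M$. Dilations conjugate $U(a)$ to $U(na)=U(a)^n$ for each
$n\ge1$. So the eigenvalues of $U(a)$ are roots of unity, some $U(a)^n$ is
unipotent, and hence $U(a)$ is unipotent. The map $a\mapsto\log U(a)$ is
additive and locally bounded, and thus linear. Write it as
$\sum_ia_i\partial_i$.

For $\eps=2|a|$ we have $v(a)=(\delta_\eps)_*[(\eps^{-D}v)(a/\eps)]$. The
state in brackets has norm $O(\eps^{-M_0-1})$ in $B_1$. By \eqref{rem},
$\|v(a)-\pi(v(a))\|_{B_r}=O(\eps^2)$ for each fixed $r$. Hence
\[v(a)=v+\sum_ia_i\,\partial_iv+O(|a|^2)\quad\text{in }\cH_\tau(B_r).\]
Translating this estimate, we see that $v(\cdot)$ is differentiable, with
partial derivatives $(\partial_iv)(\cdot)$. These are again fields, and the
lemma follows by induction.
\end{proof}

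\begin{lemma}\label{lem:mob}
A M\"obius map $g$ that is finite at $x$ induces a linear map $g_*$ from
fields of order $M$ at $x$ to fields of order $M$ at $gx$. These maps
respect composition and preserve all correlations
$\langle v_1(x_1)\cdots v_N(x_N)\rangle$. For simple $\tau$ with at least
one end,
\[g_*(\Phi_\tau(x))=|g'(x)|^{\Delta_\tau}\,\Phi_\tau(gx).\]
\end{lemma}

\begin{proof}
Choose $C_1$ such that $g(B(x,r))\subset B':=B(gx,C_1r)$ for small $r$. For
sources in $B(x,r)$, let $g_*\Psi_\alpha$ be the right side of \eqref{cov}.
Let $\zeta$ be a probe on $B'$. The paths that count for $\zeta$ stay in
$LB'$, whose closure avoids $g(\infty)$ when $r$ is small. So we can pull
$\zeta$ back to an environment $g^{-1}\zeta$ outside $B(x,r)$, with
$F_c=\R^3\setminus g^{-1}(LB'\setminus O_c)$. By (K),
\[g_*\Psi_\alpha(\zeta)=\Psi_\alpha(g^{-1}\zeta),\qquad
w_{B(x,r)}(g^{-1}\zeta)\le Cw_{B'}(\zeta).\]
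By \eqref{mean}, the values on probes on $B'$ control the norm in $RB'$.
Hence $g_*$ extends to an operator $\cH_\tau(B(x,r))\to\cH_\tau(RB')$ whose
norm stays bounded as $r\to0$. It commutes with restrictions, so it maps
fields of order $M$ to fields of order $M$. The composition rule and the
invariance of correlations hold for sources by (K), and extend by
continuity.

By Proposition~\ref{prop:pf} and Lemma~\ref{lem:field}, the fields of order
$\Delta_\tau$ at the origin are the multiples of $\Phi_\tau$. So if $g0=0$,
then $g_*\Phi_\tau=c(g)\Phi_\tau$ for a character $c$. It is positive
because $\Phi_\tau\in\cH^+$. The group fixing $0$ is generated by dilations,
reflections in planes through $0$, and the maps $s_a$ obtained by
conjugating translations with the inversion. Reflections have order two, and
$s_a$ is conjugate to $s_a^2$, so $c=1$ on both. Since
$c(\delta_\eps)=\eps^{\Delta_\tau}$, we get $c(g)=|g'(0)|^{\Delta_\tau}$.
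Translations give the general case.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cov}}

Let $\tau_j$ be the simple type formed by the half-edges at $j$, let
$\alpha_j$ be the plain source given by the points $z_i$, and pair the ends
according to the edges of $\Gamma$. Write $\Phi_j=\Phi_{\tau_j}$ and define
\[\cG_\Gamma(x_1,\dots,x_N)=\langle\Phi_1(x_1)\cdots\Phi_N(x_N)\rangle.\]
By \eqref{cov} and Proposition~\ref{prop:pf}, $\Delta_{\tau_j}=\Delta_j$ and
\[\eps^{-\xi_j}\Psi_{\eps\alpha_j}=\eps^{-\Delta_j}(\delta_\eps)_*\Psi_{\alpha_j}
\longrightarrow c_{\alpha_j}\Phi_j\quad\text{in }\cH_{\tau_j}(B_r)\]
for every $r$. Lemma~\ref{lem:prod} gives the limit, and Lemmas
\ref{lem:smooth} and \ref{lem:mob} give smoothness and covariance.

For positivity, write $\cG_\Gamma$ as in \eqref{cut}; the integrand is
nonnegative. Represent the edges by disjoint arcs that join the
corresponding spheres $\partial(LB^j)$ and otherwise avoid all the closed
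balls $\overline{LB^l}$. With positive measure, the paths of $\eta$ stay in
thin neighborhoods of these arcs and have endpoints close to theirs. Then
$\chi=1$ and all the probes $\zeta_j$ are clear, so the integrand is
positive. \hfill$\square$

\subsection{Operator product expansion: proof of Theorem \ref{thm:ope}}

By scaling, we may assume that $x_1,\dots,x_l\in B_1$. Let $v_1,\dots,v_l$
be fields, and let $\tau$ be the type of their product. Since products
commute with dilations,
\begin{equation}\label{ope}
v_1(\eps x_1)\cdots v_l(\eps x_l)
=(\delta_\eps)_*\big[(\eps^{-D}v_1)(x_1)\cdots(\eps^{-D}v_l)(x_l)\big].
\end{equation}
Lemma~\ref{lem:spec} expands the right side in fields at the origin, to any
order, in $\cH_\tau(B_r)$ for each fixed $r$.

Take $v_j=\Phi_j$, with ends paired along the edges inside $\{1,\dots,l\}$,
and put $C_\Delta(x)=\Pi_\Delta[\Phi_1(x_1)\cdots\Phi_l(x_l)]$. Then
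\eqref{ope} becomes
\[\eps^{\Delta_1+\dots+\Delta_l}\,\Phi_1(\eps x_1)\cdots\Phi_l(\eps x_l)
=\sum_{\Delta\in\Sigma_\tau,\ \Re\Delta\le M}\eps^DC_\Delta(x)+o(\eps^M).\]
Take $r$ small and multiply by the remaining fields, using
Lemma~\ref{lem:prod} and associativity. This gives the stated expansion,
with
\[\cG_\Delta(y)[v]=\langle v(0)\,\Phi_{l+1}(x_{l+1})\cdots\Phi_N(x_N)\rangle,\]
with $\Sigma$ from Proposition~\ref{prop:sigma}, and with $V_\Delta=0$ for
$\Delta\notin\Sigma_\tau$. Smoothness follows from Lemma~\ref{lem:smooth}.

It remains to exhibit a logarithm. Let $x$ be a unit vector. Take one edge
from $\eps x$ to $-\eps x$, and one of another color from $2x$ to $-2x$. Let
$p(\eps)$ be the probability that the two paths meet. Here all $\xi_j=0$,
and Theorem~\ref{thm:cov} with $z_i=0$ shows that $\eps\,\cG_\Gamma$ is a
constant multiple of $1-p(\eps)$.

By (M), the first path reaches $S_r$ with probability comparable to $\eps/r$
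for $r\ge4\eps$. Until it has moved a further distance $r/2$, its law is
comparable to that of Brownian motion. So with conditional probability at
least $c$, this further piece has Newtonian capacity at least $cr$. On the
other hand, a subset of $\overline B_r$ has capacity at most $Cr$.
Integrating over $r$, the part of the first path in $\overline B_1$ has
expected capacity comparable to $\eps\log(1/\eps)$.

The second path hits a compact subset of $\overline B_1$ with probability
comparable to its capacity, and the first leaves $B_1$ with probability
$O(\eps)$. Therefore
\[c\,\eps\log(1/\eps)\le p(\eps)\le C\eps\log(1/\eps).\]
Suppose the expansion with $M=1$ had no logarithms. Then $p(\eps)$ would be
a finite sum of powers $\eps^\Delta$, plus $o(\eps)$. The upper bound rules
out terms with $\Re\Delta<1$. Hence $p(\eps)=O(\eps)$, which contradicts the
lower bound. \hfill$\square$

\end{document}
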